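\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\def\e{\varepsilon}\def\R{\mathbb R}\def\Sb{\mathbb S}\def\M{\mathcal M}
\def\Q{\mathcal Q}\def\d{\mathrm d}\def\HH{\mathcal H}\def\N{\mathcal N}
\def\G{\mathcal G}\def\K{\mathcal K}\def\E{\mathcal E}\def\PP{\mathcal P}
\def\T{\mathsf T}\def\n{\mathsf n}\def\m{\mathfrak m}\def\1{\mathbf 1}
\def\lv{\langle v\rangle}\def\Err{\mathrm{Err}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\newtheorem{nb}{Remark}
\numberwithin{equation}{section}

\title[Relaxation of an isolated Fermi gas]{Eventual regularity and exponential relaxation for large solutions to the inhomogeneous Boltzmann-Fermi-Dirac equation in an isolated rough box}
\author{Claude}
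\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the spatially inhomogeneous Boltzmann-Fermi-Dirac equation for hard spheres or cutoff hard potentials in a three-dimensional box. The walls preserve the speed of every particle, and they are specular up to an arbitrarily weak and arbitrarily fine roughness. For every non-saturated initial datum of finite energy we construct a global solution which, after a finite time, decays pointwise faster than any power of the velocity and converges exponentially to the Fermi-Dirac statistics with the initial mass and energy. The same holds for every weak solution that obeys the balance laws and the entropy inequality. The constants depend on the datum only through its mass and energy. We assume no smallness of the datum or of the quantum parameter, and no bound on the hydrodynamic fields.
\end{abstract}

\maketitle
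\tableofcontents

\section{Introduction}

\subsection{The Boltzmann-Fermi-Dirac equation in a box}
This paper shows that an isolated gas of fermions reaches equilibrium exponentially fast from an \emph{arbitrary, spatially inhomogeneous} state. The gas fills $\Omega=(0,1)^3$, and its density $0\le f(t,x,v)\le\e^{-1}$ solves
\begin{equation}\label{eq:BFD}
\partial_tf+v\cdot\nabla_xf=\Q(f):=\iint_{\R^3\times\Sb^2}B\,\PP(f)\,\d\sigma\,\d v_*,\qquad f(0)=f^{\rm in},
\end{equation}
where
\[
\PP(f)=f'f'_*(1-\e f)(1-\e f_*)-ff_*(1-\e f')(1-\e f'_*).
\]
Here $f_*,f',f'_*$ are the values of $f$ at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|v-v_*|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|v-v_*|}2\sigma .
\]
With $\theta$ the angle between $\sigma$ and $v-v_*$, we assume
\begin{equation}\label{eq:B}
B=b(\cos\theta)|v-v_*|^\gamma,\qquad\gamma\in(0,1],\qquad0<b_0\le b\le b_1<\infty .
\end{equation}
Hard spheres correspond to $\gamma=1$ and constant $b$. The quantum parameter $\e>0$ is arbitrary. Replacing $(f,b)$ by $(\e f,b/\e)$, \emph{we take $\e=1$ from now on}. The side length of the box can be absorbed in $b$ as well.

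Each face of $\Omega$ is divided into finitely many rectangles, called \emph{cells}, which may be as small as one likes. Let $\n$ be the outer normal and $\mathcal R_yv=v-2(v\cdot\n(y))\n(y)$. We fix $\alpha\in(0,1]$ and impose, for $y$ in a cell $\Sigma$ and $v\cdot\n(y)<0$,
\begin{equation}\label{eq:wall}
\begin{gathered}
f(t,y,v)=(1-\alpha)f(t,y,\mathcal R_yv)+\alpha\,g(t,y,|v|),\\
g(t,y,r)=\frac1{\pi|\Sigma|}\int_\Sigma\int_{\omega\cdot\n>0}f(t,y',r\omega)\,\omega\cdot\n\,\d\omega\,\d S(y').
\end{gathered}
\end{equation}
Thus a particle is reflected specularly with probability $1-\alpha$. Otherwise it leaves a random point of the same cell, in a random direction, \emph{with the same speed}. This is the law of Fuchs \cite{Fu} for electrons at a rough surface, with a positive roughness length. Each cell acts like a quasi-elastic probe in mesoscopic physics \cite{dJB}.

The wall exchanges neither mass nor energy with the gas, and it has no temperature. Every function of $|v|$ satisfies \eqref{eq:wall}, so only the collisions can thermalize the gas.

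\subsection{Notations and notion of solution}
We write $\T=\partial_t+v\cdot\nabla_x$, $\lv=(1+|v|^2)^{1/2}$, and
\[
m_k=\int_{\R^3}f\lv^k\d v,\qquad\|u\|_{L^1_k}=\iint_{\Omega\times\R^3}|u|\lv^k,\qquad\|u\|_{L^\infty_k}=\operatorname*{ess\,sup}_{\Omega\times\R^3}|u|\lv^k .
\]
The set $\Gamma=\partial\Omega\times\R^3$ and its parts $\Gamma_\pm=\{\pm v\cdot\n>0\}$ carry the measure $\d\mu=|v\cdot\n|\,\d S\,\d v$. The energy above the speed $R$ is
\[
\E_R(t)=\int_\Omega\int_{|v|>R}f(t,x,v)|v|^2\,\d v\,\d x .
\]
The entropy is $\HH(f)=\iint\mathsf h(f)$, with $\mathsf h(s)=s\log s+(1-s)\log(1-s)$. Its production by the collisions and the wall is bounded below by
\[
\mathcal D(f)=\frac14\int_\Omega\iiint B\,\PP(f)^2+2\alpha\int_{\Gamma_+}|f-g|^2\,\d\mu .
\]

\begin{defi}\label{def:sol}
A \emph{mild solution} is a function $0\le f\le1$ in $L^\infty(\R_+;L^1_2)$ which satisfies \eqref{eq:BFD} in integral form along almost every characteristic, and whose traces satisfy \eqref{eq:wall}. It is \emph{admissible} if, for all $0\le s\le t$, the flux $\int_s^t\int_\Gamma f\lv^2\d\mu$ is finite,
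\begin{equation}\label{eq:bal}
\Big[\iint f\varphi\Big]_s^t+\int_s^t\!\int_\Gamma f\varphi\,v\cdot\n\,\d S\,\d v=\int_s^t\!\iint f\,v\cdot\nabla_x\varphi\qquad\text{for }\varphi=1,\ |v|^2,\ x\cdot v,\ |x|^2,
\end{equation}
and
\begin{equation}\label{eq:H}
\HH(f(t))+\int_s^t\mathcal D(f)\le\HH(f(s)).
\end{equation}
\end{defi}

By Lemma~\ref{lem:gain} below, the gain and loss terms of a mild solution are integrable over bounded sets of times and velocities. No renormalization is needed, and $f$ is continuous in time with values in $L^1$. The identities \eqref{eq:bal} are instances of the conservation of energy and of the local conservation of mass and momentum.

We fix $\varrho,E>0$ with
\begin{equation}\label{eq:nonsat}
5E>\Big(\frac{3\varrho}{4\pi}\Big)^{2/3},
\end{equation}
and consider initial data such that
\begin{equation}\label{eq:data}
0\le f^{\rm in}\le1,\qquad\iint f^{\rm in}=\varrho,\qquad\iint f^{\rm in}|v|^2=3\varrho E .
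\end{equation}
At given mass, \eqref{eq:nonsat} excludes only the ground state, which is the indicator function of a centred ball of velocities. By \cite[Proposition 3]{Lu}, there is a unique centred Fermi-Dirac statistics $\M=(1+e^{a_1|v|^2+a_2})^{-1}$ satisfying \eqref{eq:data}. Unless stated otherwise, the constants $c,C>0$ depend only on $B,\alpha,\varrho,E$ and the cells.

The relative entropy $\HH(f|\M)=\iint[\mathsf h(f)-\mathsf h(\M)-\mathsf h'(\M)(f-\M)]$ satisfies, for all small $\zeta>0$,
\begin{equation}\label{eq:CKP}
\|f-\M\|_{L^1_2}\le\zeta^{-1}\HH(f|\M)+C\zeta,\qquad\HH(f|\M)\le C\|f-\M\|_{L^1_2}^{3/4}+C\|f-\M\|_{L^1_2}.
\end{equation}
Indeed, by convex duality its integrand is at least $y|f-\M|-\M(e^y-1-y)$ for all $y\ge0$, and we take $y=\zeta\lv^2$. The second bound follows from the $\frac34$-H\"older continuity of $\mathsf h$.

\subsection{Relaxation to equilibrium}
For the spatially homogeneous equation, Lu \cite{Lu} classified the equilibria. Strong convergence, without a rate, was proved by Lu and Wennberg \cite{LW} and by Liu and Lu \cite{LL}. Borsoni and Lods \cite{BL} obtained the first rate. It is algebraic, and requires $\e$ to be small in terms of $f^{\rm in}$ so that the solution stays away from saturation. Their work is the starting point of ours. Pointwise bounds for homogeneous solutions were later given by An and Park \cite{AP}.

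For the inhomogeneous equation, large solutions were constructed in \cite{Do,Li,Al}. For hard spheres, regularity and decay rates are known near equilibrium, see \cite{OW}. For the classical Boltzmann equation in three dimensions, the rates of Desvillettes and Villani \cite{DV} and of Gualdani, Mischler and Mouhot \cite{GMM} for large solutions require a priori bounds which are uniform in time. The recent work \cite{HJ} is also conditional. Unconditional pointwise bounds are known in one space dimension \cite{Zh}. Golding and Henderson \cite{GH} used the Pauli bound to construct large smooth solutions of the Landau-Fermi-Dirac equation with Coulomb potential. Their bounds grow in time, and they leave open both harder potentials and the long-time behaviour.

\subsection{The role of fast particles}
The transformation $f\mapsto f(\Lambda^{3+\gamma}t,\Lambda^{2+\gamma}x,v/\Lambda)$ preserves \eqref{eq:BFD} and the Pauli bound, and multiplies the energy by $\Lambda^{-1-3\gamma}$. The problem is therefore energy-supercritical: an arbitrarily small energy can produce strongly nonlinear behaviour at small scales and high speeds. For classical models with very hard potentials, implosions do occur \cite{BC,JS}.

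There is a second obstacle. A fixed share of the energy could be carried by a thin jet of very fast particles. Such a jet has almost no mass and produces almost no entropy. It could also clear a channel for itself, so that Povzner's inequality \cite{Po} would not slow it down. We use the rough wall to exclude this.

\subsection{Main results}
Our first result says that closeness to $\M$ in the supercritical norm $L^1_2$ creates pointwise decay.

\begin{theo}[\textbf{Appearance of pointwise bounds}]\label{theo:reg}
There exist $\epsilon_1>0$ and constants $A_k$ with the following property. If an admissible solution satisfies $\|f(t)-\M\|_{L^1_2}\le\epsilon_1$ for $t\in[t_0,t_0+1]$, then
\[
\|f(t)\|_{L^\infty_k}\le A_k\qquad\text{for all }k\ge0\text{ and }t\in[t_0+\tfrac12,t_0+1].
\]
\end{theo}

The main result has no smallness assumption.

\begin{theo}[\textbf{Exponential convergence to equilibrium}]\label{theo:main}
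Assume \eqref{eq:B} and \eqref{eq:nonsat}. There exist $T_*,\lambda>0$ and constants $\mathbf C_k$, depending only on $B,\alpha,\varrho,E$ and the cells, such that the following holds.
\begin{enumerate}
\item[(i)] Every admissible solution whose datum obeys \eqref{eq:data} satisfies
\begin{equation}\label{eq:main}
\|f(t)-\M\|_{L^\infty_k}\le\mathbf C_k\,e^{-\lambda t}\qquad\text{for all }t\ge T_*\text{ and }k\ge0 .
\end{equation}
\item[(ii)] For every $f^{\rm in}$ obeying \eqref{eq:data}, there is a global mild solution which satisfies \eqref{eq:main}.
\end{enumerate}
\end{theo}

With \eqref{eq:CKP}, this gives an exponential $H$-theorem and the non-saturation bound.

\begin{cor}
The solutions in Theorem~\ref{theo:main} satisfy $\HH(f(t)|\M)\le Ce^{-3\lambda t/4}$ for all $t\ge0$. After increasing $T_*$, they also satisfy $1-f\ge\frac12(1-\M(0))>0$ for $t\ge T_*$.
\end{cor}

\begin{nb}
We claim neither regularity nor uniqueness on $[0,T_*]$. The solution in (ii) is any limit of the velocity truncations of Appendix~\ref{app:cauchy}, and we do not know that it is admissible on $[0,T_*]$. Some of its energy might escape to infinite velocities. The theorem shows that all of it is back by the time $T_*$.
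\end{nb}

\begin{nb}
The rate $\lambda$ is constructive, whereas $T_*$ and $\mathbf C_k$ come from a compactness argument. The proof needs $\alpha>0$ and cells of positive size. The perfectly specular box, the torus, and the law \eqref{eq:wall} with cells reduced to points are not covered.
\end{nb}

The proof rests on two estimates.
\begin{itemize}
\item A fast particle scattered by the wall is unlikely to meet the small set where the gas is far from uniform. It starts a cascade of collisions with slow particles, which multiplies the number of fast ones. The wall cannot receive more particles of a given speed than it emits, so the flux of fast particles must be small (Proposition~\ref{prop:cascade}).
\item Convex functions of the collision invariant $|v-\kappa x|^2$ obey Povzner's inequality and decrease along fast trajectories. Together with the flux bound and the Loomis--Whitney inequality, this yields an iteration of De Giorgi type on $\E_R$ (Proposition~\ref{prop:iter}).
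\end{itemize}
As in Leray's work on the Navier--Stokes equations \cite{Le}, dissipation then brings every solution into the regime where regularity is known.

\subsection{Organization of the paper}
Section~\ref{sec:reg} proves Theorem~\ref{theo:reg} and Section~\ref{sec:main} proves Theorem~\ref{theo:main}. Appendix~\ref{app:weak} contains a weak continuity lemma. Appendix~\ref{app:cauchy} treats the Cauchy problem.

\section{Pointwise bounds: proof of Theorem~\ref{theo:reg}}\label{sec:reg}

We treat the equation and its truncations together. For $n\in[1,\infty]$, let $B_n$ be the restriction of $B$ to collisions whose four speeds are at most $n$. An \emph{$n$-solution} is an admissible solution for the kernel $B_n$ which vanishes for $|v|>n$. With $\bar f=\1_{|v|\le n}-f$, it solves
\[
\T f=\Q_n(f)=\G\bar f-\N f,\qquad\G=\iint Bf'f'_*\bar f_*,\qquad\N=\iint Bf_*\bar f'\bar f'_* .
\]
We prove Theorem~\ref{theo:reg} for all $n$-solutions, with constants independent of $n$.

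\subsection{General estimates on the gain operator}
Write $v'=v+y$, $v'_*=v+z$ and $v_*=v+y+z$, with $y\perp z$. Carleman's representation reads $\d\sigma\,\d v_*=4|y+z|^{-1}\delta(y\cdot z)\,\d y\,\d z$. Since $\gamma\le1$, for $\Xi\ge0$ we have
\begin{equation}\label{eq:carl}
\iint B\,\Xi\,\d\sigma\,\d v_*\le4b_1\int_{\R^3}|y|^{\gamma-2}\int_{y^\perp}\Xi\,\d z\,\d y ,
\end{equation}
and the same holds with $y$ and $z$ exchanged. Let $\Q^+=\iint Bf'f'_*$, and let $\Q_\ell^+$ be the part of this integral where $\max(|v'|,|v'_*|)>\ell$.

\begin{lem}\label{lem:gain}
If $0\le f\le1$, $\ell\ge0$, $L\ge1$ and $k\ge0$, then
\begin{gather}
\int_{|v|\le L}\Q_\ell^+\,\d v\le CL^3\int_{|w|>\ell}\langle w\rangle f(w)\,\d w,\label{eq:gain1}\\
\Q^+(v)\le C_k\lv^{-k}\,m_{4k+24}^{1/4},\label{eq:gain2}\\
\sup_{|v|\le L}\Q^+(v)\le C_L(1+m_1),\qquad m_1\le C(1+m_2^{4/5}).\label{eq:gain3}
\end{gather}
\end{lem}

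\begin{proof}
Let $w$ be the faster of $v',v'_*$. Then $|v|\le2|w|$, and the slower one lies in a planar set of area at most $\pi|w|^2$. So \eqref{eq:carl} gives
\[
\Q_\ell^+(v)\le C\int_{|w|>\ell,\ 2|w|\ge|v|}\frac{\langle w\rangle^3f(w)}{|v-w|^2}\,\d w .
\]
Now \eqref{eq:gain1} follows from $\int_{|v|\le L}|v-w|^{-2}\d v\le CL^3\langle w\rangle^{-2}$. For \eqref{eq:gain2}, use H\"older's inequality, $f^4\le f$, and $\sup_v\int\langle w\rangle^{-4}|v-w|^{-8/3}\d w<\infty$. For \eqref{eq:gain3}, split the integrals at $|w|=2L$ and at $|w|=1+m_2^{1/5}$ respectively.
\end{proof}

We call a collision \emph{frontal} if $|\cos\theta|\le\frac12$. All sides of the rectangle $v,v',v_*,v'_*$ then have length between $\frac12|v-v_*|$ and $\frac{\sqrt3}2|v-v_*|$. Hence, in a frontal collision with $|v_*|\le|v|/20$,
\begin{equation}\label{eq:front}
\tfrac25|v|\le|v'|,\ |v'_*|,\ |v'-v|,\ |v'_*-v|\le|v| .
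\end{equation}

\subsection{Trajectories issued from the wall}
We extend all functions to $x\in\R^3$ by reflection across the faces. Specular trajectories become straight lines. When a line crosses a plane $\{x_i\in\mathbb Z\}$, the value of $f$ is replaced by $(1-\alpha)f+\alpha g$. Consecutive crossings are at most $\sqrt3$ apart, so the product of the factors $1-\alpha$ over a length $\ell$ is at most $Ce^{-c\ell}$.

\begin{lem}\label{lem:av}
For $0\le\beta\in L^{6/5}(\Omega)$, extended by reflection, and $\ell>0$,
\[
\int_{\partial\Omega}\int_{\Sb^2}\beta(y+\ell\omega)\,\d\omega\,\d S(y)\le C(1+\ell^{-5/6})\|\beta\|_{L^{6/5}(\Omega)} .
\]
\end{lem}

\begin{proof}
Enlarge the face $\{y_3=0\}$ to the full period $(0,2)^2$. Its contribution becomes $\frac{2\pi}\ell\int_{(0,2)^2\times(-\ell,\ell)}\beta$, and we apply H\"older's inequality. The other faces are similar.
\end{proof}

Let $\epsilon_0>0$ be a small constant, fixed in Proposition~\ref{prop:cascade}, and let $R\ge400$. We say that $f$ satisfies $(\mathbf H_R)$ on a time interval $I$ if there is a radial function $0\le F(v)\le1$, vanishing for $|v|>\sqrt R$, such that
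\[
\frac\varrho2\le\int F\le2\varrho,\qquad\sup_{t\in I}\|\beta(t)\|_{L^{6/5}(\Omega)}\le\epsilon_0,\qquad\text{where }\ \beta(t,x)=\int|f-F|\lv\,\d v .
\]
We set $\beta=0$ for $t\notin I$. Clearly $(\mathbf H_R)$ implies $(\mathbf H_{R'})$ for $R'\ge R$. When $f$ and $F$ have bounded energies, \eqref{eq:gain3} bounds $\beta(t)$ in $L^{5/4}$, so that
\begin{equation}\label{eq:interp}
\|\beta(t)\|_{L^{6/5}}\le C\|f(t)-F\|_{L^1_1}^{1/6}.
\end{equation}

Under $(\mathbf H_R)$ we put
\[
a=\min(f,F),\qquad\rho_a=\int a\,\d v\le2\varrho,\qquad\N_a=\iint Ba_*\bar f'\bar f'_*,
\]
and we let $\N_a^{\rm fr}$ be the part of $\N_a$ due to frontal collisions. For $R\le|v|\le n$,
\begin{equation}\label{eq:rates}
\N_a\le C|v|^\gamma\rho_a,\qquad0\le\N-\N_a\le C|v|^\gamma\beta,\qquad\N_a^{\rm fr}\ge|v|^\gamma(c_1-C_1\beta).
\end{equation}
The first two bounds are immediate. For the third, we have $\rho_a\ge\varrho/2-\beta$, and \eqref{eq:front} gives $\bar f'\bar f'_*\ge1-f'-f'_*$ and $F'=F'_*=0$. By \eqref{eq:carl} and \eqref{eq:front}, the integral of $Ba_*(f'+f'_*)$ over frontal collisions is at most $CR|v|^{\gamma-2}\beta$.

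Fix a time $t$, a speed $r$ and a sign $\pm$. We call $(y,\omega)\in\partial\Omega\times\Sb^2$ \emph{clear} if $y\pm\ell\omega\in\Omega$ for $0<\ell\le\frac12$ and
\[
\int_0^{1/2}\beta(t\pm\ell/r,\,y\pm\ell\omega)\,\d\ell\le\frac{c_1}{4C_1}.
\]
By Lemma~\ref{lem:av} and Chebyshev's inequality, if $\epsilon_0$ is small, then
\begin{equation}\label{eq:clear}
\text{over each cell, the clear pairs have }|\omega\cdot\n|\,\d\omega\,\d S\text{-measure at least }c .
\end{equation}

\subsection{The collision cascade}

\begin{prop}\label{prop:cascade}
There exist $\epsilon_0>0$ and $R_0$ such that the following holds. Let $U\ge R\ge R_0$, and let $f$ be an $n$-solution satisfying $(\mathbf H_R)$ on $I=[t_0,t_1]$. Then
\begin{equation}\label{eq:cascade}
\int_I\int_{\Gamma\cap\{|v|>U\}}f\,|v|\Big(\frac{|v|}U\Big)^{\gamma/2}\d\mu\,\d t\le CU^{-\gamma}\big(U^2\mathfrak F_U+\E_U(t_1)\big),
\end{equation}
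where $\mathfrak F_U=\int_I\int_\Omega\rho_a\int_{|v|>U}f|v|^\gamma$.
\end{prop}

\begin{proof}
Let $\eta\in(0,\gamma/2]$, to be chosen, and set
\[
\psi=|v|^{2-\eta}\1_{|v|>U},\qquad\varpi=|v|^{\gamma-1}\psi .
\]
In this proof, an unlabelled $\int$ is taken over $I\times\Omega\times\R^3$.

\smallskip\noindent\emph{Step 1: generations.} Define
\[
\mathcal Ah=\1_{|v|>U}\iint B(h'a'_*+a'h'_*)\bar f\bar f_*\,\d\sigma\,\d v_* .
\]
Let $h_0,h_1,\dots\ge0$ vanish at time $t_0$ and solve
\begin{align*}
\T h_0+\N h_0&=0,&h_0|_{\Gamma_-}&=(1-\alpha)h_0\circ\mathcal R+\alpha g\1_{|v|>U},\\
\T h_{j+1}+\N h_{j+1}&=\mathcal Ah_j,&h_{j+1}|_{\Gamma_-}&=(1-\alpha)h_{j+1}\circ\mathcal R .
\end{align*}
They are given by integration along the unfolded lines. Since $a$ vanishes for $|v|>U$, the bound $h\le f\1_{|v|>U}$ implies $\mathcal Ah\le\G\bar f$. By induction on $J$, we obtain $h:=h_0+\dots+h_J\le f\1_{|v|>U}$, also for the traces.

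The law \eqref{eq:wall} preserves speeds, so
\[
\int_I\int_{\Gamma_+}h\psi\,\d\mu\le\int_I\int_{\Gamma_+}f\psi\,\d\mu=\int_I\int_{\Gamma_-}g\psi\,\d\mu<\infty .
\]
Thus the net outgoing flux of $h\psi$ is nonpositive. Integrating the equation for $h$ against $\psi$ gives
\begin{equation}\label{eq:count}
\sum_{j<J}\int\psi\,\mathcal Ah_j\le U^{-\eta}\E_U(t_1)+\int\psi\,\N h .
\end{equation}
Put
\[
\Phi_0=\alpha\int_I\int_{\Gamma_-}g\varpi\,\d\mu<\infty,\qquad\Phi_{j+1}=\int\varpi\,\mathcal Ah_j .
\]

\smallskip\noindent\emph{Step 2: late generations are small.} By Duhamel's formula, $h_j$ is the density of particles which are created by its source and fly freely. They are removed at rate $\N$, and with probability $\alpha$ at each crossing. The distance to removal by a wall has mean at most $\sqrt3/\alpha$. Also, $\N_a/|v|\le CU^{\gamma-1}$ by \eqref{eq:rates}. Using Jensen's inequality for the second bound, we get
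\begin{equation}\label{eq:gen}
\int\psi|v|^\gamma h_j=\int\varpi|v|h_j\le C\Phi_j,\qquad\int\varpi\,\N_ah_j\le\big(1-e^{-C_2U^{\gamma-1}}\big)\Phi_j ,
\end{equation}
where $C_2$ does not depend on $\eta$. If $|v|>U$ and $|v_*|\le\sqrt R$, concavity and conservation of energy give
\[
\varpi'+\varpi'_*\le2^{(1-\gamma+\eta)/2}(1+U^{-1})\varpi .
\]
By the pre-postcollisional change of variables,
\[
\Phi_{j+1}\le2^{(1-\gamma+\eta)/2}(1+U^{-1})\big(1-e^{-C_2U^{\gamma-1}}\big)\Phi_j .
\]
We fix $\eta$ small and $R_0$ large, so that $\Phi_j\le\vartheta^j\Phi_0$ with a constant $\vartheta<1$. The smallness of $\eta$ is needed only when $\gamma=1$.

\smallskip\noindent\emph{Step 3: early generations rarely meet the perturbation.} We claim that
\begin{equation}\label{eq:kill}
\int\psi|v|^\gamma\beta\,h_j\le C^{j+1}\epsilon_0\Phi_0 .
\end{equation}
Define a kernel $\pi(v,\d w)$ on $\{|v|,|w|>U\}$ by
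\[
\int_{\R^3}\chi(w)\,\pi(v,\d w)=\frac1{|v|}\iint BF_*(\chi'+\chi'_*)\,\d\sigma\,\d v_* ,
\]
for $\chi$ vanishing on $\{|w|\le U\}$. Its mass is at most $C$, and it is supported in $|w|\le2|v|$. It commutes with rotations, because $F$ is radial.

In the iterated Duhamel formula for $h_j$, we drop $\N$ and the factors $\bar f$, and we replace $a$ by $F$. A unit mass emitted at $(t,y)$ with velocity $v_0$ then contributes to the left side of \eqref{eq:kill} at most
\[
C^{j+1}\varpi(v_0)\int_{\R^{3j}}\prod_{i<j}\pi(v_i,\d v_{i+1})\int_{\R_+^{j+1}}e^{-c\sum\ell_i}\,\beta\Big(t+\sum_{i=0}^j\frac{\ell_i}{|v_i|},\ y+X\Big)\d\ell_0\cdots\d\ell_j,
\]
where $X=\sum_{i=0}^j\ell_iv_i/|v_i|$.

On each cell, $g$ depends neither on $y$ nor on the direction of $v_0$. It therefore suffices to bound the integral of this expression over $y\in\partial\Omega$ and over all directions of $v_0$. The resulting measure on $(v_0,\dots,v_j)$ is invariant under simultaneous rotations. These rotate $X$ and leave the time argument of $\beta$ unchanged. Averaging over them, Lemma~\ref{lem:av} lets us replace $\beta$ by $C\epsilon_0(1+|X|^{-5/6})$. As $\ell_j$ varies, $X$ runs along a line at unit speed, so $\int_0^\infty e^{-c\ell_j}|X|^{-5/6}\d\ell_j\le C$. This proves \eqref{eq:kill}.

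\smallskip\noindent\emph{Step 4: multiplication.} In every collision, $|v'|^{2-\eta}+|v'_*|^{2-\eta}\ge|v|^{2-\eta}$. Under \eqref{eq:front}, strict concavity improves the right side by a factor $1+c$. Hence, for $|v|>U$ and $|v_*|\le\sqrt R$,
\[
\psi'+\psi'_*-\psi\ge c\,\psi\,\1_{\rm frontal}-2U^{2-\eta}.
\]
It follows that
\[
\sum_{j<J}\int\psi\,(\mathcal Ah_j-\N_ah_j)\ge c\int\psi\,\N_a^{\rm fr}h_0-CU^{2-\eta}\mathfrak F_U .
\]
We insert this in \eqref{eq:count} and use \eqref{eq:rates}, \eqref{eq:gen} and \eqref{eq:kill}. All terms are finite, and
\begin{equation}\label{eq:up}
\int\psi|v|^\gamma h_0\le CU^{-\eta}\big(U^2\mathfrak F_U+\E_U(t_1)\big)+\big(C\vartheta^J+C^{J+1}\epsilon_0\big)\Phi_0 .
\end{equation}

On the other hand, a particle emitted along a clear pair survives a flight of length $\frac12$ with probability at least $c$, by \eqref{eq:rates}. Either this flight ends before $t_1$, or it is in progress at time $t_1$. By \eqref{eq:clear} and $\varpi\le\psi$,
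\[
c\,\Phi_0\le\int\psi|v|^\gamma h_0+U^{-\eta}\E_U(t_1).
\]
We choose $J$ large and then $\epsilon_0$ small, and absorb the last term of \eqref{eq:up}. This gives $\Phi_0\le CU^{-\eta}(U^2\mathfrak F_U+\E_U(t_1))$. Since $\gamma-\eta\ge\gamma/2$, the left side of \eqref{eq:cascade} is at most $2\alpha^{-1}U^{\eta-\gamma}\Phi_0$.
\end{proof}

\subsection{Self-improvement of the energy tail}

\begin{prop}\label{prop:iter}
For every integer $N\ge10^4$ there is $R(N)$ such that the following holds for $R\ge R(N)$ and $\bar R=R^{201/200}$. Let $f$ be an $n$-solution satisfying $(\mathbf H_R)$ and $\E_R\le R^{-N}$ on $I=[t_0,t_1]$, where $t_1-t_0\le1$. Then
\[
\E_{\bar R}\le\bar R^{-N-1}\qquad\text{on }[t_0+R^{-\gamma/2},t_1].
\]
\end{prop}

\begin{proof}
Here constants may depend on $N$, and $R$ is large in terms of $N$. Set
\[
\delta=R^{-N},\qquad L=\delta^{-1/162},\qquad q=200N,\qquad I_1=[t_0+R^{-1},t_1].
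\]
Then $(R/\bar R)^{2q}=R^{-2N}$. All errors will be bounded by multiples of
\[
\Err:=\bar R^3L^{-1}\delta+L^5\delta^{28/27}+R^{8-2N}\le3\bar R^3\delta^{163/162}.
\]

\smallskip\noindent\emph{Step 1: dispersion.} Let $\rho=\int_{2R<|v|\le2L}f\,\d v$. We show that
\begin{equation}\label{eq:disp}
\int_{I_1}\int_\Omega\rho^{4/3}\le CL^2\delta^{28/27}.
\end{equation}
In this step we do not unfold. For $2R<|v|\le2L$, consider the line $s\mapsto\xi+sv$. Add the incoming trace of $f$, if the line enters $\Omega$ during $I$, to $\int_I(\1_\Omega\Q^+)(s,\xi+sv,v)\,\d s$. Let $Z(\xi,v)$ be the minimum of this sum and $1$. Then $f(t,x,v)\le Z(x-tv,v)$ for $t\in I_1$.

For these velocities $\Q^+=\Q_R^+$. Moreover $\mathfrak F_R\le CR^{\gamma-2}\delta$. Thus \eqref{eq:gain1} and \eqref{eq:cascade} give $\|Z\|_{L^1}\le CL^3\delta$.

Given $v_1,\dots,v_4$, let $D$ be the determinant of the vectors $(1,v_i)\in\R^4$. The Loomis--Whitney inequality \cite{LoW}, written in this basis, states that
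\[
\int_{\R^4}\prod_{i=1}^4Z(x-tv_i,v_i)^{1/3}\,\d t\,\d x\le|D|^{-1/3}\prod_{i=1}^4\|Z(\cdot,v_i)\|_{L^1}^{1/3}.
\]
We use $Z\le Z^{1/3}$, integrate in the $v_i$, and apply H\"older's inequality:
\[
\int_{I_1}\int_\Omega\rho^4\le\|Z\|_{L^1}^{4/3}\Big(\int_{|v_i|\le2L}|D|^{-1/2}\Big)^{2/3}\le CL^7(L^3\delta)^{4/3}.
\]
The integral of $|D|^{-1/2}$ converges, because $|D|$ is the product of the distances from $v_2$ to a point, from $v_3$ to a line, and from $v_4$ to a plane. Finally $\iint\rho\le\delta$ and $\iint\rho^{4/3}\le(\iint\rho)^{8/9}(\iint\rho^4)^{1/9}$, which gives \eqref{eq:disp}.

\smallskip\noindent\emph{Step 2: a Povzner inequality.} Consider the convex function
\[
\Psi(s)=\begin{cases}(s/\bar R^2)^q,&0\le s\le\bar R^2,\\1+q(s/\bar R^2-1),&s\ge\bar R^2.\end{cases}
\]
It is the sum of an affine function and of a function $0\le\Psi_0\le q$ supported in $[0,\bar R^2]$. For $\kappa\in\{0,R/2\}$, so that $|\kappa x|\le R$ in $\Omega$, put
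\[
\varphi_\kappa=\Psi(|v-\kappa x|^2),\qquad Y_\kappa(t)=\iint f\varphi_\kappa .
\]
We use \eqref{eq:bal} for the affine part and the mild formulation for $\Psi_0$. This shows that $\varphi_\kappa$ obeys \eqref{eq:bal} with the additional term $\int_s^t\int_\Omega\mathcal C_\kappa$ on the right, where
\[
\mathcal C_\kappa=\iiint_{|v_*|\le|v|}Bff_*\bar f'\bar f'_*\,\Delta,\qquad\Delta=\varphi_\kappa'+\varphi_{\kappa*}'-\varphi_\kappa-\varphi_{\kappa*} .
\]
Since $|v-\kappa x|^2$ is a collision invariant, $\Delta$ is unchanged if $\Psi$ is replaced by $\Psi_0$. We claim that, for some constant $K\ge40$,
\begin{equation}\label{eq:povz}
\mathcal C_\kappa+c\,\mathfrak f\le C\bar R^3L^{-1}\int_{|v|>R}f|v|^2\,\d v+CL^3\rho^{4/3}+CR^{7-2N},
\end{equation}
with the friction term
\[
\mathfrak f=\int_{|v_*|\le2R}f_*\,\d v_*\int_{KR<|v|\le L}f\,|v|^\gamma\min(1,|v|/\bar R)^{2q}\,\d v .
\]
We split the integral into four regions.

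(a) $|v|>L$. Here $\Delta\le q\1_{|v'|\le2\bar R}+q\1_{|v'_*|\le2\bar R}$. The contribution is at most $C\int_{|v|\le2\bar R}\Q_L^+$, and \eqref{eq:gain1} applies.

(b) $2R<|v_*|\le|v|\le L$. The contribution is at most $CL\rho^2\le CL^3\rho^{4/3}$.

(c) $|v_*|\le2R$ and $|v|\le KR$. Here $\Delta\le CR^{-2N}$, so the contribution is at most $CR^{7-2N}$.

(d) $|v_*|\le2R$ and $KR<|v|\le L$. Let $s,s_*,s',s'_*$ be the values of $|\cdot-\kappa x|^2$ at the four velocities. Put $S=s+s_*=s'+s'_*$ and $S_0=\min(S,\bar R^2)$. Then
\[
\Delta\le\Psi(S)-\Psi(s)-P,\qquad P=\Psi(s'+s'_*)-\Psi(s')-\Psi(s'_*)\ge0 .
\]
Since $s_*\le9R^2$ and $S_0\ge(K-1)^2R^2$,
\[
\Psi(S)-\Psi(s)\le s_*\Psi'(S_0)\le9q(K-1)^{-2}\Psi(S_0).
\]
By convexity, $P$ is nondecreasing in $s'$ and in $s'_*$. In a frontal collision, \eqref{eq:front} gives $s',s'_*\ge|v|^2/9\ge S_0/18$, and so $P\ge(2^q-2)18^{-q}\Psi(S_0)$. For $K$ large enough, therefore,
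\[
\int_{\Sb^2}b\,\bar f'\bar f'_*\Delta\,\d\sigma\le-c\,\Psi(S_0)+C\int_{\rm frontal}(f'+f'_*)\,\d\sigma .
\]
The first term produces $-c\,\mathfrak f$. In the second we have $2R<|v'|,|v'_*|\le L$. By \eqref{eq:carl} and $f\le1$, it contributes at most
\[
CR^2L\iint_{2R<|v|,|w|\le L}\frac{f(v)f(w)}{|v-w|^2}\,\d w\,\d v\le CL^3\rho^{4/3}.
\]
This proves \eqref{eq:povz}. By \eqref{eq:disp}, the right side of \eqref{eq:povz} has integral at most $C\Err$ over $I_1\times\Omega$.

\smallskip\noindent\emph{Step 3: decay.} Let $[s,t]\subset I_1$. The radial function $\varphi_0$ has no net flux at the wall, so
\begin{equation}\label{eq:mono}
Y_0(t)+c\int_s^t\int_\Omega\mathfrak f\le Y_0(s)+C\Err .
\end{equation}
Now let $\kappa=R/2$ and $w=v-\kappa x$. Then
\[
v\cdot\nabla_x\varphi_\kappa=-2\kappa\Psi'(|w|^2)\,v\cdot w\le-\kappa\Psi'(|w|^2)(|w|^2-R^2)\le-\frac R4\varphi_\kappa+CR^{1-2N}\1_{|v|\le3R}.
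\]
Hence
\begin{equation}\label{eq:virial}
\frac R4\int_s^tY_\kappa\le Y_\kappa(s)+W+C\Err,\qquad W=\int_s^t\int_\Gamma f|\varphi_\kappa-\varphi_0|\,\d\mu .
\end{equation}

The speeds below $KR$ contribute at most $C\Err$ to $W$. Let $U$ run over the numbers $2^iKR\le\bar R$, $i\ge0$. For $|v|>KR$,
\[
|\varphi_\kappa-\varphi_0|\le CR|v|\sum_UU^{-2}(U/\bar R)^{2q}\1_{|v|>U}.
\]
We apply \eqref{eq:cascade} on $[s,t]$ for each $U$, and we sum by means of
\[
\sum_U(U/\bar R)^{2q}\1_{|v|>U}\le C\min(1,|v|/\bar R)^{2q},\qquad\sum_U\frac{|v|^2}{U^2}(U/\bar R)^{2q}\1_{|v|>U}\le C\varphi_0 .
\]
In $\mathfrak F_U$ we use $\rho_a\le\int_{|v_*|\le2R}f_*$ when $|v|\le L$, and $\rho_a\le2\varrho$ when $|v|>L$. With \eqref{eq:mono}, this yields
\[
W\le CR^{1-\gamma}\Big(\int_s^t\int_\Omega\mathfrak f+\frac\delta L+Y_0(t)\Big)+C\Err\le CR^{1-\gamma}\big(Y_0(s)+\Err\big).
\]

The weights $\varphi_\kappa$ and $\varphi_0$ are comparable for $|v|\ge2R$. Thus $Y_\kappa\le C(Y_0+\Err)$ and $Y_0\le C(Y_\kappa+\Err)$. From \eqref{eq:virial} and \eqref{eq:mono} we conclude that
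\[
(t-s)Y_0(t)\le C_3R^{-\gamma}Y_0(s)+C_3\Err .
\]
For $t-s=2C_3R^{-\gamma}$ this gives $Y_0(t)\le\frac12Y_0(s)+R\,\Err$. Also $Y_0\le C$ on $I$. If $t\ge t_0+R^{-\gamma/2}$, we can iterate $cR^{\gamma/2}$ times, and we find
\[
\E_{\bar R}(t)\le\bar R^2Y_0(t)\le C\bar R^2\big(e^{-cR^{\gamma/2}}+R\,\Err\big)\le C\bar R^6\delta^{163/162}.
\]
This is at most $\bar R^{-N-1}$ for large $R$, because $\frac{163}{162}N>\frac{201}{200}(N+7)$.
\end{proof}

\subsection{Conclusion to the proof of Theorem~\ref{theo:reg}}
Let $t_0=0$ and $N_1=10^4$. Given $R_1$, put $R_{j+1}=R_j^{201/200}$. We fix $R_1\ge R(N_1)$ large and then $\epsilon_1$ small. We can thus ensure that $\sum R_j^{-\gamma/2}\le\frac14$, that $\E_{R_1}\le R_1^{-N_1}$ on $[0,1]$, and, by \eqref{eq:interp}, that $(\mathbf H_{R_1})$ holds with $F=\M\1_{|v|\le\sqrt{R_1}}$.

\smallskip\noindent\emph{Moments.} Set $N_{j+1}=N_j+1$ if $R_{j+1}\ge R(N_j+1)$, and $N_{j+1}=N_j$ otherwise. Then $N_j\to\infty$, and Proposition~\ref{prop:iter} gives $\E_{R_j}\le R_j^{-N_j}$ on $[\frac14,1]$ for all $j$. Summing over the shells $R_j<|v|\le R_{j+1}$, we obtain $\|f(t)\|_{L^1_k}\le C_k$ there, for every $k$. By \eqref{eq:gain2},
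\begin{equation}\label{eq:Mk}
\Q^+\le C_k\lv^{-k}M_k,\qquad M_k=m_{4k+24}^{1/4},\qquad\sup_{1/4\le t\le1}\|M_k(t)\|_{L^4(\Omega)}\le C_k .
\end{equation}

\smallskip\noindent\emph{Bounds on the wall.} Let $g^*(s,r)$ be the essential supremum of $g(t,y,r)$ over $t\in[s,1]$ and $y\in\partial\Omega$, for $s\ge\frac14$. It vanishes for $r>n$. Let $r\le n$ be large, and follow an outgoing trajectory of speed $r$ backwards over the length $r^{\gamma/2}$.

In Duhamel's formula, the weights of the values of $g$ add up to at most $1$. The value at the end of the path has weight at most $Ce^{-cr^{\gamma/2}}$. For a clear pair, \eqref{eq:rates} shows that the values of $g$ are also damped by a factor $e^{-c_1r^{\gamma-1}/4}$. We average over a cell and use \eqref{eq:clear}, \eqref{eq:Mk} and Lemma~\ref{lem:av}:
\[
g^*(s+r^{\gamma/2-1},r)\le(1-cr^{\gamma-1})\,g^*(s,r)+C_kr^{-k}.
\]
After $\lfloor r^{1-\gamma/2}/8\rfloor$ iterations, we get $g^*(\frac38,r)\le Ce^{-cr^{\gamma/2}}+C_kr^{1-k}$ for every $k$.

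\smallskip\noindent\emph{Bounds in the interior.} For $t\ge\frac7{16}$, Duhamel's formula over the time $\frac1{16}$ now gives
\begin{equation}\label{eq:duh}
f(t,x,v)\le C_k\lv^{-k}\Big(1+\int_0^{1/16}M_k(t-s,x-sv)\,\d s\Big).
\end{equation}
H\"older's inequality on unit cubes of velocities shows that
\[
\int\lv^{-4}M_k(t-s,x-sv)\,\d v\le Cs^{-3/4}\|M_k(t-s)\|_{L^4(\Omega)} .
\]
Hence every $m_k$, and so every $M_k$, is bounded on $[\frac7{16},1]\times\Omega$. A second use of \eqref{eq:duh}, for $t\ge\frac12$, ends the proof.\qed

\section{Exponential convergence to equilibrium: proof of Theorem~\ref{theo:main}}\label{sec:main}

\subsection{Uniform decay of the relative entropy}
We first show that small dissipation forces a solution to be close to a function of $|v|$.

\begin{lem}\label{lem:obs}
Let $p\in\{1,2\}$, $L\ge1$, $L^{-1}\le r\le L$ and $T=1+6L$. Let $u(t,x,\omega)$ be a bounded solution of $\partial_tu+r\omega\cdot\nabla_xu=S$ on $(0,T)\times\Omega\times\Sb^2$ which obeys \eqref{eq:wall}, with wall average $g$. Let $\Pi u$ be the mean of $u$ over $(0,1)\times\Omega\times\Sb^2$. Then the $L^p$ norms of $u-\Pi u$ and of its traces over the time interval $(0,1)$ are at most $C_L\omega_0$, where
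\[
\omega_0=\|S\|_{L^p}+\|u_+-g\|_{L^p} .
\]
Here $u_+$ is the outgoing trace, the last two norms are taken over $(0,T)$, and traces are measured with $|\omega\cdot\n|\,\d\omega\,\d S\,\d t$.
\end{lem}

\begin{proof}
By \eqref{eq:wall}, the incoming trace is also within $\omega_0$ of $g$. Write $g_i(t)$ for the value of $g$ on the cell $\Sigma_i$, and let $\Sigma_i,\Sigma_j$ lie on different faces. On the chords $[y,y']$ joining their interiors, the measure $|\omega\cdot\n|\,\d\omega\,\d S$ has a positive continuous density with respect to $\d S(y)\,\d S(y')$. The length $|y-y'|$ is a submersion on some open set. Its law therefore dominates $c\,\d\ell$ on an interval $J_{ij}$. Integrating the equation along these chords gives
\[
\int_0^{1+4L}\int_{J_{ij}}|g_j(t+\ell/r)-g_i(t)|^p\,\d\ell\,\d t\le C_L\omega_0^p .
\]

Two departure times at distance at most $|J_{ij}|/2L$ share an interval of arrival times of at least that length. Hence $\iint_{|t-t'|\le c/L}|g_i(t)-g_i(t')|^p\le C_L\omega_0^p$. Covering $(0,1+4L)$ by short overlapping intervals, we see that $g_i$ is within $C_L\omega_0$ of a constant $c_i$ in $L^p(0,1+4L)$. The displayed inequality then gives $|c_i-c_j|\le C_L\omega_0$. Two cells of the same face are compared through a third cell.

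So both traces are within $C_L\omega_0$ of a single constant. Following each point forwards to the wall, the same holds for $u$ on $(0,1)$, and hence for $\Pi u$.
\end{proof}

\begin{prop}\label{prop:unif}
For every $\zeta>0$ there are $T(\zeta)$ and $j(\zeta)$ with the following property. Let $f$ be an $n$-solution with $n\ge j(\zeta)$, whose mass and energy are within $1/j(\zeta)$ of $\varrho$ and $3\varrho E$. Then $\|f(t)-\M\|_{L^1_2}\le\zeta$ for all $t\ge T(\zeta)$.
\end{prop}

\begin{proof}
The relative entropy also obeys \eqref{eq:H}, and it is bounded by \eqref{eq:CKP}. If the statement fails, \eqref{eq:CKP} provides $\zeta'>0$ and $n_j$-solutions $f_j$ with $\HH(f_j|\M)\ge\zeta'$ on $[0,j^2]$. Here $n_j\ge j$, and the masses and energies converge to those of $\M$. After a shift in time, we may assume that
\[
\int_0^j\mathcal D(f_j)\le C/j,\qquad\HH(f_j(0)|\M)\ge\zeta'.
\]

\smallskip\noindent\emph{Step 1: homogeneity.} By \eqref{eq:gain1} and the energy bound, collisions with $|v_*|>\ell$ contribute $O(1/\ell)$ to the $L^1$ norm of $\Q_{n_j}(f_j)$ over a bounded set of times and velocities. The contribution of the other collisions tends to $0$ with $\mathcal D$. So $\Q_{n_j}(f_j)\to0$ in $L^1$ on such sets.

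Let $F_j(|v|)=\Pi f_j$. This function has the same mass and energy as $f_j$. By Lemma~\ref{lem:obs}, $f_j-F_j$ and its traces tend to $0$ in $L^1$ over $\{0<t<1,\ |v|\le L\}$, for each $L$. The functions $t\mapsto\iint_{|v|\le L}|f_j-F_j|$ are uniformly Lipschitz, by Lemma~\ref{lem:gain}. With the energy bound, we get
\begin{equation}\label{eq:hom}
\sup_{0\le t\le1}\|f_j(t)-F_j\|_{L^1_1}\to0 .
\end{equation}

\smallskip\noindent\emph{Step 2: no energy is hidden at large speeds.} By \eqref{eq:hom} and \eqref{eq:interp}, there is a fixed $R\ge R_0$ such that $f_j$ satisfies $(\mathbf H_R)$ on $[0,1]$ for large $j$, with $F=F_j\1_{|v|\le\sqrt R}$. Proposition~\ref{prop:cascade} with $U=R$ gives, for $L\ge R$,
\[
\int_0^1\int_{\Gamma\cap\{|v|>L\}}f_j|v|\,\d\mu\,\d t\le CL^{-\gamma/2}.
\]
We use \eqref{eq:bal} on $[0,1]$ with $\varphi=x\cdot v$. The bracket tends to $0$ by \eqref{eq:hom}, since $F_j$ is radial. By the convergence of the traces and the divergence theorem,
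\begin{align*}
\int F_j|v|^2\,\d v&=\int_{\Gamma\cap\{|v|\le L\}}F_j\,(x\cdot v)\,v\cdot\n\,\d S\,\d v+O(L^{-\gamma/2})+o(1)\\
&=\int_{|v|\le L}F_j|v|^2\,\d v+O(L^{-\gamma/2})+o(1).
\end{align*}
Along a subsequence, $F_j$ therefore converges weakly-$*$ to a radial function $F$ with the mass and the energy of $\M$.

\smallskip\noindent\emph{Step 3: strong convergence.} By \eqref{eq:hom} and the bound on $\mathcal D$, we have $\PP(F_j)\to0$ in $L^1_{\rm loc}(\d v\,\d v_*\,\d\sigma)$. The polynomial
\begin{equation}\label{eq:cubic}
\PP(f)=f'f'_*(1-f-f_*)-ff_*(1-f'-f'_*)
\end{equation}
has degree three, so Lemma~\ref{lem:weak} gives $\PP(F)=0$. By Lu's classification \cite{Lu}, a nonzero solution $0\le F\le1$ of $\PP(F)=0$ with finite mass and energy is a Fermi-Dirac statistics or the indicator function of a ball. As $F$ is radial and \eqref{eq:nonsat} holds, $F=\M$.

To exclude oscillations we use a positivity argument in the spirit of \cite{LL}. Let $u_j=F_j-\M$, let $V$ be a weak-$*$ limit of $u_j^2$, and let $\chi=\1_{|v|\le L}$. We expand $u_j\PP(F_j)$ in powers of $u_j$. Lemma~\ref{lem:weak} applies to all terms except the product of the four values of $u_j$. With $\xi_j=\chi u_j$, it gives
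\begin{multline*}
\iiint V\big[\M'\M'_*(1-\M_*)+\M_*(1-\M')(1-\M'_*)\big]\chi\chi_*\chi'\chi'_*\\
+\lim_j\iiint\xi_j\,\xi_{j*}\,\xi_j'\,\xi'_{j*}=0 .
\end{multline*}
The last integral is nonnegative, since it equals
\[
8\int_{\R^3}\int_0^\infty s^2\Big(\int_{\Sb^2}\xi_j(w+s\omega)\,\xi_j(w-s\omega)\,\d\omega\Big)^2\d s\,\d w .
\]
Hence $V=0$. By \eqref{eq:hom} and the convergence of the masses and energies, $f_j(0)\to\M$ in $L^1_2$. In view of \eqref{eq:CKP}, this contradicts $\HH(f_j(0)|\M)\ge\zeta'$.
\end{proof}

\subsection{\texorpdfstring{From $L^1$ to weighted $L^\infty$ bounds}{From L1 to weighted L-infinity bounds}}
The next two subsections adapt to our wall the $L^2$--$L^\infty$ method of Guo \cite{Gu} and the splitting of \cite{Ca,GMM}. From now on $n=\infty$.

We fix a radial function $0<\phi\le1$, decaying faster than any power, such that $\M\le\phi^4$ and $\min(1,\inf_kA_k\lv^{-k})\le\phi^4$. Set
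\[
\K V=\iint B\big[V'\phi'_*+\phi'V'_*+\phi'\phi'_*V_*+\phi V_*+\phi\phi_*(V'+V'_*)\big]\,\d\sigma\,\d v_* .
\]
The function $\nu=\G(\M)+\N(\M)$ is radial, and $\nu_0\lv^\gamma\le\nu\le C\lv^\gamma$ for some $\nu_0>0$. If $0\le f\le\phi$ and $u=f-\M$, then
\begin{equation}\label{eq:diff}
|\Q(f)+\nu u|=\big|(\G(f)-\G(\M))(1-f)-(\N(f)-\N(\M))f\big|\le\K|u| .
\end{equation}
Likewise, the linearization of $\Q$ at $\M$ is $\mathcal L=K-\nu$, with $|Ku|\le\K|u|$.

\begin{lem}\label{lem:K}
There are $k\ge5$ and $L_0$ such that
\begin{equation}\label{eq:K1}
\K[\langle\cdot\rangle^{-k}]\le\tfrac18\nu\lv^{-k}\qquad\text{for }|v|\ge L_0 .
\end{equation}
Moreover, for $V=V(v)\ge0$ and every $\zeta>0$,
\begin{equation}\label{eq:K2}
\K V\le\zeta\sup_v\lv^kV+C_\zeta\int V\,\d v .
\end{equation}
\end{lem}

\begin{proof}
By \eqref{eq:carl}, $\K V(v)\le C\int(|v-w|^{-2}+\langle w\rangle)V(w)\,\d w$. This gives \eqref{eq:K2}.

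For $V=\langle\cdot\rangle^{-k}$, the last three terms of $\K V$ decay faster than any power. By \eqref{eq:carl}, the first two are at most
\[
\frac C{k-2}\int\phi(w)|v-w|^{\gamma-2}\langle p\rangle^{2-k}\,\d w,
\]
where $C$ does not depend on $k$, and $p$ is the distance from $0$ to the plane $v+(v-w)^\perp$. We have $p^2\ge|v|^2-|w|^2$. Splitting at $|w|=|v|^{1/2}$, we find that the upper limit of $\lv^{k-\gamma}\K V$ at infinity is at most $C/(k-2)$. It remains to take $k$ large.
\end{proof}

We keep this value of $k$. Given $T>0$ and $\lambda\ge0$, we write $[u]=\sup_{0\le t\le T}e^{\lambda t}\|u(t)\|_{L^\infty_k}$. The constants below do not depend on $T$. Let $\mathsf U(t)$ be the semigroup of free transport with the law \eqref{eq:wall}, described in Appendix~\ref{app:cauchy}.

\begin{lem}\label{lem:LinfL1}
Let $0\le\lambda\le\nu_0/2$. If $[u]<\infty$, $u$ obeys \eqref{eq:wall}, and $|\T u+\nu u|\le\K|u|+|S|$, then
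\[
[u]\le C\Big(\|u(0)\|_{L^\infty_k}+[S]+\sup_{0\le t\le T}e^{\lambda t}\|u(t)\|_{L^1}\Big).
\]
\end{lem}

\begin{proof}
Put $V=e^{\lambda t}|u|$, $\rho=\int V\,\d v$ and $D_0=\|u(0)\|_{L^\infty_k}+[S]$. By Duhamel's formula,
\[
V(t)\le CD_0\lv^{-k}+\int_0^te^{-\nu s/2}\,\mathsf U(s)\K V(t-s)\,\d s .
\]
For $|v|\ge L_0$, \eqref{eq:K1} bounds the integral by $\frac14[u]\lv^{-k}$. For all $v$, \eqref{eq:K2} bounds it by $C\zeta[u]+C_\zeta w$, where
\[
w(t)=\int_0^te^{-\nu_0s/2}\,\mathsf U(s)\rho(t-s)\,\d s\le C\|\rho\|_\infty .
\]
Taking $\zeta$ small, we obtain $[u]\le C(D_0+\|\rho\|_\infty)$.

Next, $\T w+\frac{\nu_0}2w=\rho$. Let $g^*(r)$ be the supremum of the wall averages of $w$ at speed $r$. We follow outgoing trajectories backwards. A fixed fraction of them have a first chord longer than $\frac12$. So Lemma~\ref{lem:av} gives
\[
g^*(r)\le(1-c\langle r\rangle^{-1})\,g^*(r)+Cr^{-1}\sup_t\|\rho(t)\|_{L^{6/5}} .
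\]
Also $w\le g^*(|v|)+\int_0^te^{-\nu_0s/2}\rho(t-s,x-sv)\,\d s$, and
\[
\int_{|v|\le L}\rho(t-s,x-sv)\,\d v\le C_L(1+s^{-3/4})\|\rho(t-s)\|_{L^4}.
\]
Hence $\int_{|v|\le L}w\,\d v\le C_L\sup_t\|\rho(t)\|_{L^4}$, and
\[
\|\rho\|_\infty\le CD_0+C(L^{3-k}+L^3\zeta)[u]+C_{L,\zeta}\|\rho\|_\infty^{3/4}\sup_t\|\rho(t)\|_{L^1}^{1/4}.
\]
We choose $L$ large, then $\zeta$ small, and conclude by Young's inequality.
\end{proof}

\subsection{Decay for the linearized equation}

\begin{prop}\label{prop:lin}
There is $\lambda_0\in(0,\nu_0/2]$ such that the following holds with $\lambda=\lambda_0$. Let $u$ solve $\T u=\mathcal Lu+S$ and \eqref{eq:wall}, with $[u]<\infty$ and $\iint u=\iint u|v|^2=0$ at all times. Then
\[
[u]\le C\big(\|u(0)\|_{L^\infty_k}+[S]\big).
\]
\end{prop}

\begin{proof}
\emph{Step 1: the Hilbert setting.} Let $\m=\M(1-\M)$. In the variable $z=u/\sqrt\m$, the operator $-\mathcal L$ becomes $\mathbf L=\nu-\mathbf K$, with
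\[
\mathbf Kz=\iint B\big(\sqrt{\m_*\m'_*}\,z'+\sqrt{\m_*\m'}\,z'_*-\sqrt{\m'\m'_*}\,z_*\big)\,\d\sigma\,\d v_* .
\]
By \eqref{eq:carl}, the kernel of $\mathbf K$ is bounded by $C(1+|v-w|^{-2})e^{-c|v-w|^2}$. So $\mathbf K$ is bounded on $L^2$. With $\xi=z/\sqrt\m$,
\[
\langle\mathbf Lz,z\rangle=\frac14\iiint B\sqrt{\m\m_*\m'\m'_*}\,(\xi'+\xi'_*-\xi-\xi_*)^2 .
\]
As $\m$ is comparable to the Maxwellian $\M/(1-\M)$, this form is comparable to the classical linearized Dirichlet form. For hard potentials, the latter controls the squared Gaussian $L^2$ distance from $\xi$ to $\operatorname{span}\{1,v,|v|^2\}$, see \cite{BM}. Thus $\langle\mathbf Lz,z\rangle\ge c\|z-\mathbf Pz\|^2_{L^2_v}$, where $\mathbf P$ is the orthogonal projection onto the five-dimensional kernel of $\mathbf L$. Moreover, on the shell $\mathcal O=\{1<|v|<2\}$, the Cauchy--Schwarz inequality gives $\|\mathbf Lz\|^2_{L^2(\mathcal O)}\le C\langle\mathbf Lz,z\rangle$.

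Consider the map $u\mapsto\int_0^te^{-\nu s}\,\mathsf U(s)Ku(t-s)\,\d s$. For large $\Lambda$, it is a contraction for $\sup_te^{-\Lambda t}\|u/\sqrt\m\|_{L^2}$. By Lemma~\ref{lem:K}, it is also a contraction for $\sup_te^{-\Lambda t}\|u\|_{L^\infty_k}$. The linear problem is therefore well posed in both spaces, with the same solution on their intersection.

Let $z$ be a solution of $\T z+\mathbf Lz=0$ in this intersection. The energy estimate gives
\[
\Theta:=\|z(0)\|_{L^2}^2-\|z(13)\|_{L^2}^2\ge\int_0^{13}\Big(2\int_\Omega\langle\mathbf Lz,z\rangle+\alpha\int_{\Gamma_+}|z-g|^2\,\d\mu\Big)\d t ,
\]
where $g$ is the wall average of $z$. By Lemma~\ref{lem:obs} with $p=L=2$, the norm of $z-\Pi z$ in $L^2((0,1)\times\Omega\times\mathcal O)$ is at most $C\Theta^{1/2}$. The same then holds for $\mathbf Pz-\Pi\mathbf Pz$. This function takes values in $\ker\mathbf L$, where the norms of $L^2(\mathcal O)$ and $L^2(\R^3)$ are equivalent. Hence
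\[
\int_0^1\|z-\Pi\mathbf Pz\|_{L^2}^2\,\d t\le C\Theta,\qquad\Pi\mathbf Pz\in\mathcal Z:=\operatorname{span}\{\sqrt\m,|v|^2\sqrt\m\}.
\]
The flow is a contraction in $L^2$ which fixes $\mathcal Z$, so it preserves $\mathcal Z^\perp$. On $\mathcal Z^\perp$ we have shown that $\|z(13)\|_{L^2}^2\le C\Theta$. By density, the flow decays on $\mathcal Z^\perp$ like $e^{-2\lambda_0t}$, for some $\lambda_0\in(0,\nu_0/2]$.

\smallskip\noindent\emph{Step 2: splitting.} Let $D_0=\|u(0)\|_{L^\infty_k}+[S]$. By \eqref{eq:K1} and the contraction principle, the problem
\[
\T u_1+\nu u_1=\1_{|v|>L_0}Ku_1+S,\qquad u_1(0)=u(0),
\]
with the law \eqref{eq:wall}, has a solution with $[u_1]\le CD_0$. Then $u_2=u-u_1$ vanishes initially and solves
\[
\T u_2=\mathcal Lu_2+\1_{|v|\le L_0}Ku_1 .
\]
The last source has bounded support and is at most $CD_0e^{-\lambda_0t}$. By Step 1, the component of $u_2/\sqrt\m$ in $\mathcal Z^\perp$ has norm at most $CD_0e^{-\lambda_0t}$. So has its component in $\mathcal Z$, because $u_2$ has the mass and energy of $-u_1$. Hence $\|u(t)\|_{L^1}\le CD_0e^{-\lambda_0t}$, and Lemma~\ref{lem:LinfL1} gives the result.
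\end{proof}

\subsection{Conclusion to the proof of Theorem~\ref{theo:main}}
Let $T_*=T(\epsilon_1)+1$. By Proposition~\ref{prop:unif} and Theorem~\ref{theo:reg}, an admissible solution with datum \eqref{eq:data} satisfies
\begin{equation}\label{eq:final}
f(t)\le\phi^4\ \text{ for }t\ge T_*,\qquad\|f(t)-\M\|_{L^1_2}\le\zeta\ \text{ for }t\ge T(\zeta).
\end{equation}
For (ii), let $f_n$ and their limit $f$ be given by Proposition~\ref{prop:exist}. For each $\zeta$, the bounds \eqref{eq:final} hold for $f_n$ when $n$ is large. They pass to the weak limit. The first one also shows that $f(t)$ has the mass and energy of $\M$ for $t\ge T_*$. From here on, the two cases are treated together.

Let $u=f-\M$. By \eqref{eq:diff} and Lemma~\ref{lem:LinfL1}, for $s\ge T_*$ and $T>0$,
\[
\|u(s+T)\|_{L^\infty_k}\le Ce^{-\lambda_0T}+C\sup_{t\ge s}\|u(t)\|_{L^1}.
\]
So $\|u(t)\|_{L^\infty_k}\to0$, uniformly over the solutions considered.

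Let $S=\Q(f)-\mathcal Lu$. Each monomial of \eqref{eq:cubic} contains $f'f'_*$ or $ff_*$, and each term of $S$ contains at least two factors $u$. Since $|u|\le\|u\|_{L^\infty}^{3/4}\phi$,
\[
|S|\le C\|u\|_{L^\infty}^{3/2}\iint B(\phi'\phi'_*+\phi\phi_*),\qquad\text{and so}\qquad\|S\|_{L^\infty_k}\le C\|u\|_{L^\infty_k}^{3/2}.
\]
We apply Proposition~\ref{prop:lin} on $[T_1,T_1+T]$, with time counted from $T_1\ge T_*$:
\[
[u]\le C\|u(T_1)\|_{L^\infty_k}+C[u]\sup_{t\ge T_1}\|u(t)\|_{L^\infty_k}^{1/2}.
\]
The last term is absorbed if $T_1$ is large, independently of $f$ and $T$. Letting $T\to\infty$, we obtain $\|u(t)\|_{L^\infty}\le Ce^{-\lambda_0t}$ for $t\ge T_*$. As $|u|\le\|u\|_{L^\infty}^{1/2}\phi^2$, the estimate \eqref{eq:main} holds for every weight, with $\lambda=\lambda_0/2$.\qed

\appendix

\section{Weak continuity of cubic terms}\label{app:weak}

The following fact underlies the stability theory of Lions \cite{Li}. We include a short proof.

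\begin{lem}\label{lem:weak}
Let $\xi^1_j,\xi^2_j,\xi^3_j$ converge weakly-$*$ in $L^\infty(\R^3)$. Evaluate them at three distinct points among $v,v_*,v',v'_*$. Then their product converges weakly-$*$ in $L^\infty(\d v\,\d v_*\,\d\sigma)$ to the corresponding product of the limits.
\end{lem}

\begin{proof}
By the symmetries of the measure, we may take the points $v$, $v'=v+y$ and $v'_*=v+z$. By density, it suffices to use a bounded test function $\chi(v,y,z)$ supported in $\{|v|\le L,\ L^{-1}\le|y|,|z|\le L\}$. We absorb the Jacobian of Carleman's representation in $\chi$.

For fixed $v$, the operator $\mathcal V\xi(y)=\int\chi\,\delta(y\cdot z)\,\xi(z)\,\d z$ is bounded on $L^2$ by Schur's test. The kernel of $\mathcal V\mathcal V^*$ is at most $C|y\times y'|^{-1}$, with $y,y'$ in a fixed annulus. By Schur's test again, $\mathcal V\mathcal V^*$ is a norm limit of operators with bounded kernels. So $\mathcal V$ is compact. Hence $\int\xi_j^2(v+y)\,\mathcal V[\xi^3_j(v+\cdot)](y)\,\d y$ converges boundedly, for each $v$, to the expected limit. We may thus integrate it against $\xi_j^1(v)$ and pass to the limit.
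\end{proof}

\section{The Cauchy problem}\label{app:cauchy}

For bounded data, the equation $\T u=0$ with the law \eqref{eq:wall} is solved by summing over the number of diffuse reflections. By Jensen's inequality, the wall does not increase the flux of a convex function of $u$ at any given speed. Hence bounded solutions are unique. They define a positive semigroup $\mathsf U(t)$, which is a contraction in every $L^p$, fixes the constants, and commutes with multiplication by functions of $|v|$.

The construction below follows \cite{Do,Li}.

\begin{prop}\label{prop:exist}
Let $f^{\rm in}$ satisfy \eqref{eq:data}. For each $n<\infty$ there is an $n$-solution $f_n$ with datum $f^{\rm in}\1_{|v|\le n}$. Every weak-$*$ limit point of $f_n$, as $n\to\infty$, is a mild solution with datum $f^{\rm in}$.
\end{prop}

\begin{proof}
On the set $\{0\le f\le\1_{|v|\le n}\}$, the map $\Q_n$ is Lipschitz in $L^\infty$. For large $\Lambda$, we have $0\le\Lambda f+\Q_n(f)\le\Lambda\1_{|v|\le n}$ on this set. So the equation
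\[
f(t)=e^{-\Lambda t}\,\mathsf U(t)f(0)+\int_0^te^{-\Lambda s}\,\mathsf U(s)\big(\Lambda f+\Q_n(f)\big)(t-s)\,\d s
\]
has a unique global solution $f_n$ in it. As the velocities are bounded, \eqref{eq:bal} holds.

For \eqref{eq:H}, we multiply the equation by $\log\frac{f_n+\zeta}{1-f_n+\zeta}$ and symmetrize. Let $P_\zeta^\pm$ be the two products in the definition of $\PP$, with $\zeta$ added to each factor. The integrand of the entropy production is then
\[
\tfrac14B_n(P^+_\zeta-P^-_\zeta)\log(P_\zeta^+/P_\zeta^-)+O(\zeta|\log\zeta|).
\]
Its lower limit as $\zeta\to0$ is at least $\frac14B_n\PP(f_n)^2$. Since $\mathsf h''\ge4$, the net outgoing flux of $\mathsf h(f_n)$ is at least
\[
\alpha\int_{\Gamma_+}\big(\mathsf h(f_n)-\mathsf h(g)\big)\,\d\mu\ge2\alpha\int_{\Gamma_+}|f_n-g|^2\,\d\mu .
\]
Fatou's lemma gives \eqref{eq:H}.

Now let $f_n\rightharpoonup f$ along a subsequence. By \eqref{eq:gain3}, $\T f_n$ is bounded in $L^{5/4}$ on bounded sets of times and velocities. The averaging lemma \cite{GLPS} states that local $L^p$ bounds on $f_n$ and $\T f_n$, with $1<p<\infty$, make the averages $\int f_n\chi(v)\,\d v$ locally compact in $L^p$, for $\chi\in C_c^\infty$. After a further extraction, $f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)$ for almost every $(t,x)$.

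By \eqref{eq:cubic} and Lemma~\ref{lem:weak}, $\PP(f_n)\rightharpoonup\PP(f)$. On bounded sets of $(t,v)$, collisions with $|v_*|>\ell$ contribute $O(1/\ell)$ in $L^1$, uniformly in $n$, by \eqref{eq:gain1}. Hence $\Q_n(f_n)\rightharpoonup\Q(f)$ weakly in $L^{5/4}$ on such sets. We may also assume that the traces converge weakly-$*$. The integral formula along characteristics and the law \eqref{eq:wall} are linear, so they pass to the limit.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} T. Allemand, Existence and conservation laws for the Boltzmann-Fermi equation in a general domain, arXiv:0910.3640.
\bibitem{AP} G. An, S. Park, On the Boltzmann-Fermi-Dirac equation for hard potential: global existence and uniqueness, Gaussian lower bound, and moment estimates, arXiv:2511.02273.
\bibitem{BM} C. Baranger, C. Mouhot, Explicit spectral gap estimates for the linearized Boltzmann and Landau operators with hard potentials, \emph{Rev. Mat. Iberoamericana} 21 (2005).
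\bibitem{BC} J. Bedrossian, J. Chen, M. P. Gualdani, S. Ji, V. Vicol, J. Yang, Finite time singularities in the Landau equation with very hard potentials, arXiv:2602.05981.
\bibitem{BL} T. Borsoni, B. Lods, Quantitative relaxation towards equilibrium for solutions to the Boltzmann-Fermi-Dirac equation with cutoff hard potentials, arXiv:2402.06807.
\bibitem{Ca} R. E. Caflisch, The fluid dynamic limit of the nonlinear Boltzmann equation, \emph{Comm. Pure Appl. Math.} 33 (1980).
\bibitem{dJB} M. J. M. de Jong, C. W. J. Beenakker, Semiclassical theory of shot noise in mesoscopic conductors, \emph{Physica A} 230 (1996).
\bibitem{DV} L. Desvillettes, C. Villani, On the trend to global equilibrium for spatially inhomogeneous kinetic systems: the Boltzmann equation, \emph{Invent. Math.} 159 (2005).
\bibitem{Do} J. Dolbeault, Kinetic models and quantum effects: a modified Boltzmann equation for Fermi-Dirac particles, \emph{Arch. Ration. Mech. Anal.} 127 (1994).
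\bibitem{Fu} K. Fuchs, The conductivity of thin metallic films according to the electron theory of metals, \emph{Proc. Cambridge Philos. Soc.} 34 (1938).
\bibitem{GH} W. Golding, C. Henderson, Global smooth solutions to the inhomogeneous Landau-Fermi-Dirac equation, arXiv:2608.31071.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame, R. Sentis, Regularity of the moments of the solution of a transport equation, \emph{J. Funct. Anal.} 76 (1988).
\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).
\bibitem{Gu} Y. Guo, Decay and continuity of the Boltzmann equation in bounded domains, \emph{Arch. Ration. Mech. Anal.} 197 (2010).
\bibitem{HJ} L. He, J.-C. Jiang, J.-I. Kim, D. Lee, S. Park, A kinetic concentration criterion for large-data Boltzmann dynamics, arXiv:2610.12093.
\bibitem{JS} N. Jiang, F. Shao, D. Wei, Z. Zhang, K. Zhou, On blow-up for the cut-off Boltzmann equation with very hard potentials, arXiv:2611.02970.
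\bibitem{Le} J. Leray, Sur le mouvement d'un liquide visqueux emplissant l'espace, \emph{Acta Math.} 63 (1934).
\bibitem{Li} P.-L. Lions, Compactness in Boltzmann's equation via Fourier integral operators and applications III, \emph{J. Math. Kyoto Univ.} 34 (1994).
\bibitem{LL} B. Liu, X. Lu, On the convergence to equilibrium for the spatially homogeneous Boltzmann equation for Fermi-Dirac particles, \emph{J. Stat. Phys.} 190 (2023).
\bibitem{LoW} L. H. Loomis, H. Whitney, An inequality related to the isoperimetric inequality, \emph{Bull. Amer. Math. Soc.} 55 (1949).
\bibitem{Lu} X. Lu, On spatially homogeneous solutions of a modified Boltzmann equation for Fermi-Dirac particles, \emph{J. Stat. Phys.} 105 (2001).
\bibitem{LW} X. Lu, B. Wennberg, On stability and strong convergence for the spatially homogeneous Boltzmann equation for Fermi-Dirac particles, \emph{Arch. Ration. Mech. Anal.} 168 (2003).
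\bibitem{OW} Z. Ouyang, L. Wu, On the quantum Boltzmann equation near Maxwellian and vacuum, \emph{J. Differential Equations} 316 (2022).
\bibitem{Po} A. Ya. Povzner, On the Boltzmann equation in the kinetic theory of gases, \emph{Mat. Sb.} 58 (1962).
\bibitem{Zh} Y. Zhu, Unconditional pointwise bounds for the hard-sphere Boltzmann equation in space dimension one, arXiv:2612.02164.
\end{thebibliography}

\end{document}
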